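\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\begin{document}
\title{Algebraicity of multivariate hypergeometric series\\ with arbitrary parameters}
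\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an effective criterion for a hypergeometric series in any number of variables to be algebraic, and one for it to be rational. The parameters are arbitrary complex numbers, the coefficients may contain any polynomial factor, and the sum may run over a rational polyhedron. The criterion combines an integrality condition in the style of Christol with one inequality for each face of the cone of summation. It extends the theorem of F\"urnsinn and Yurkevich, which treats one variable, and it needs neither the irreducibility nor the normality assumed in Beukers' criterion for $A$-hypergeometric systems.
\end{abstract}

\section{Introduction}\label{sec:intro}

Write $x=(x_1,\dots,x_d)$, $\N=\{0,1,2,\dots\}$, and $(c)_m=\Gamma(c+m)/\Gamma(c)$ for $m\in\Z$. A \emph{hypergeometric series} in $d$ variables is a series
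\begin{equation}\label{eq:F}
F(x)=\sum_{n\in\Omega}P(n)\,w(n)\,x^n,\qquad w(n)=\prod_{i\in I}\big((c_i)_{\ell_i(n)}\big)^{\eps_i}.
\end{equation}
Here $P$ is a non-zero complex polynomial, $I$ is finite, the $\ell_i\colon\Z^d\to\Z$ are non-zero linear forms, and $c_i\in\C$. We call $c_i$ a \emph{top} parameter if $\eps_i=1$ and a \emph{bottom} parameter if $\eps_i=-1$. A factor $1/n_j!=1/(1)_{n_j}$ is counted like any other. The main case is $\Omega=\N^d$, and more general sets $\Omega$ are admitted in Section~\ref{sec:result}. The class contains the functions ${}_pF_q$, the series of Appell, Horn, Lauricella and Kamp\'e de F\'eriet, and the generating functions of ratios of factorials of linear forms. We answer the following question (Theorem~\ref{thm:main}).

\begin{quote}
\emph{Which of the series \eqref{eq:F} are algebraic over $\C(x)$, and which are rational?}
\end{quote}

For $d=1$, algebraicity was settled by F\"urnsinn and Yurkevich~\cite{FY}. They delete pairs of parameters in which the top one exceeds the bottom one by a natural number, an operation they call contraction. If an integral difference between a top and a bottom parameter survives, or an irrational parameter does, the series is transcendental. Otherwise the interlacing criterion of Beukers and Heckman~\cite{BH} decides. For $d\ge2$ the most general result known to us is that of Beukers~\cite{Beukers}. It concerns irreducible systems of differential equations with rational parameters, and so it is the analogue of~\cite{BH} rather than of~\cite{FY}. It does not apply to factorial ratios, for instance, whose systems are resonant.

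The recipe of \cite{FY} does not carry over to several variables. Consider the two Appell series
\begin{equation}\label{eq:appell}
\sum_{m,n\ge0}\frac{(1)_{m+n}(\frac32)_m(\frac12)_n}{(2)_{m+n}\,m!\,n!}x^my^n
\qquad\text{and}\qquad
\sum_{m,n\ge0}\frac{(1)_{m+n}(\frac12)_m(\frac12)_n}{(2)_{m+n}\,m!\,n!}x^my^n .
\end{equation}
Their parameters agree modulo $\Z$, and both contain the pair $(1)_{m+n}/(2)_{m+n}$, which cannot be contracted. The first equals $\frac{2}{x-y}\big(\sqrt{(1-y)/(1-x)}-1\big)$, while the second is transcendental. Moreover, the second becomes algebraic if the contractible pair $(3)_{m+3n}/(2)_{m+3n}$ is inserted (Example~\ref{ex:appell}).

Nevertheless the answer is short. Suppose for simplicity that $\Omega=\N^d$, that the parameters and the coefficients of $P$ are rational, and that $\sum\eps_i\ell_i=0$. For $J\subseteq\{1,\dots,d\}$, look at the factors of $w$ that involve some $n_j$ with $j\in J$. Let $h(J)$ be the number of integral bottom parameters among them minus the number of integral top parameters. Then $F$ is algebraic if and only if its denominators contain only finitely many primes and
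\[
h(J)\le|J|\qquad\text{for all }J\neq\emptyset .
\]
It is rational if and only if, in addition, all these inequalities are strict. We also turn the condition on the denominators into a finite test.

Section~\ref{sec:history} reviews earlier work and states the theorems we rely on. The criterion is formulated in Section~\ref{sec:result}, proved in Section~\ref{sec:proof} and applied in Section~\ref{sec:examples}.

\section{Previous work}\label{sec:history}

We call a series \emph{almost integral} if its coefficients lie in $\Z[1/M]$ for some $M\ge1$. The arithmetic approach to algebraicity begins with Eisenstein's theorem. Proofs in several variables are given in \cite{Safonov,AS}.

\begin{thm}[Eisenstein]\label{thm:eis}
Every algebraic series in $\Q\ps{x_1,\dots,x_d}$ is almost integral.
\end{thm}

In one variable, Christol~\cite{Christol} characterized the almost integral hypergeometric series with rational parameters, in the spirit of Landau's criterion for factorial ratios~\cite{Landau}. Beukers and Heckman~\cite{BH} determined the irreducible hypergeometric equations with finite monodromy. Their \emph{interlacing condition} asks that, for every $\lambda$ coprime to the denominators, the points $e^{2\pi\sqrt{-1}\lambda c_i}$ alternate on the unit circle between top and bottom parameters. Rodriguez Villegas~\cite{RV} deduced that a non-trivial balanced factorial ratio in one variable has an algebraic generating function exactly when it is integral and has one more factorial below than above. The general one-variable result is the following.

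\begin{thm}[F\"urnsinn--Yurkevich \cite{FY}]\label{thm:FY}
For a hypergeometric series in one variable which is not a polynomial, algebraicity is equivalent to the parameters that survive contraction being rational and satisfying the interlacing condition.
\end{thm}

In several variables, Beukers~\cite{Beukers} considered irreducible $A$-hypergeometric systems with rational parameters and normal $A$. He showed that a count of so-called apex points decides whether all solutions are algebraic. Bod~\cite{Bod} used this to list the irreducible algebraic Appell--Lauricella and Horn functions. Rational $A$-hypergeometric functions were studied by Cattani, Dickenstein and Sturmfels~\cite{CDS}. The case of two variables was worked out by Cattani, Dickenstein and Rodriguez Villegas~\cite{CDRV}, who restrict the coefficients to lines. Adolphson and Sperber~\cite{AS} gave criteria for the $p$-integrality of $A$-hypergeometric series.

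Our necessary conditions also come from restriction to lines. We combine it with a bound on the monodromy of diagonals, for which see Harder and Kramer-Miller~\cite{HKM}. The main new point is that these conditions, together with almost integrality, are sufficient. The idea of undoing a differential operator by an arithmetic algebraicity theorem appears, for $d=1$, in a remark of \cite[\S4]{FY} based on a theorem of Andr\'e. Our treatment of hypergeometric terms as elements of $D$-modules follows Loeser and Sabbah~\cite{LS}, and their cohomological interpretation follows Dwork and Loeser~\cite{DL}.

Four further results are used. The first is \cite[Thm.~14.3]{Katz70}.

\begin{thm}[Deligne's open local monodromy theorem]\label{thm:mono}
Let $U$ be a smooth variety of dimension $m$ over $\C(t)$. The Gauss--Manin connection on each $H^j_{\rm dR}(U)$ is regular singular. Its local monodromies have roots of unity as eigenvalues and Jordan blocks of size at most $m+1$.
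\end{thm}

For the second, see \cite[\S3.2]{Katz90} and \cite[\S3]{BH}. Put $\theta=t\,\mathrm d/\mathrm dt$ and $\mathcal D=\C[t^{\pm1}][\theta]$.

\begin{thm}[Levelt, Beukers--Heckman, Katz]\label{thm:hyp}
Let
\[
H=\prod_{j=1}^{b}(\theta+\beta_j-1)-\rho\,t\prod_{i=1}^a(\theta+\alpha_i),
\]
where $\rho\neq0$ and no $\alpha_i-\beta_j$ is an integer. Then $\mathcal D/\mathcal DH$ is a simple $\mathcal D$-module. It is regular singular at $0$ and $\infty$ if and only if $a=b$. In that case the exponents are $1-\beta_j$ at $0$ and $\alpha_i$ at $\infty$, and the monodromy at $0$ has a single Jordan block for each eigenvalue.
\end{thm}

A differential module is \emph{isotrivial} if it has a horizontal basis over a finite extension of the base field. An operator is called isotrivial if its module is, that is, if it has a full basis of algebraic solutions. Isotrivial modules have zero $p$-curvature for almost all primes $p$. The converse is Grothendieck's conjecture, and we need a known case of it \cite[Thm.~2.9]{Bost}; see also \cite{CC,Andre}.

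\begin{thm}[Chudnovsky--Chudnovsky, Andr\'e, Bost]\label{thm:bost}
Let $V$ be a differential module over $\Q(t)$ whose Galois group has solvable identity component. If the $p$-curvature of $V$ vanishes for almost all $p$, then $V$ is isotrivial.
\end{thm}

The last result describes the cohomology of hypersurfaces in tori. Let $\Z^r\subseteq\Lambda\subset\Q^r$ be a lattice on which $\deg v=v_1+\dots+v_r$ takes integer values. Let $A\subset\Z^r$ be a finite set of vectors of degree $1$ containing the unit vectors, and let $K$ be the cone it spans. Let $S$ be the $\C$-algebra with basis $X^v$, $v\in K\cap\Lambda$, and let $S^\circ$ be the ideal spanned by the $X^v$ with $v$ interior to $K$. For $f=\sum_{a\in A}f_aX^a$ put
\[
f_\nu=X_\nu\frac{\partial f}{\partial X_\nu},\qquad D_\nu=X_\nu\frac{\partial}{\partial X_\nu}+f_\nu\qquad(1\le\nu\le r).
\]
Let $T$ be the torus whose character lattice is $\{v\in\Lambda:\deg v=0\}$, and let $Y\subset T$ be defined by $f/X_1=0$. The following is proved in \cite{Batyrev,Stienstra} and summarized in \cite[\S\S3--4]{KM}.

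\begin{thm}[Batyrev, Stienstra]\label{thm:bat}
Suppose that $f$ is non-degenerate with respect to the convex hull of $A$, as it is for generic $(f_a)$. Then $f_1,\dots,f_r$ is a regular sequence in $S$, and there is an isomorphism
\[
S\Big/\sum_\nu D_\nu S\;\cong\;H^{r-1}(T,Y;\C)
\]
with the following properties.
\begin{enumerate}[(i)]
\item The monomials of degree at most $j$ span the step $\Fil^{r-1-j}$ of the Hodge filtration.
\item The image of $S^\circ$ is $W_{r-2}$, the lowest step of the weight filtration.
\item The operator $\partial/\partial f_a+X^a$ corresponds to the Gauss--Manin derivative.
\end{enumerate}
\end{thm}

The isomorphism is given on monomials by explicit algebraic differential forms. It is therefore equivariant for the finite group $\operatorname{Hom}(\Lambda/\Z^r,\C^\times)$, which acts on $T$ by translations preserving $Y$.

\section{The algebraicity criterion}\label{sec:result}

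We first complete the definition of \eqref{eq:F}. We take $\Omega=\Pi\cap\Z^d$, where $\Pi\subset\R^d$ is a rational polyhedron containing $0$. Its recession cone $C=\{v:\Pi+\R_{\ge0}v\subseteq\Pi\}$ is required to have dimension $d$ and to contain no line. After a monomial change of variables we may suppose that $C\subseteq\R_{\ge0}^d$, so that $F$ lies in $\C\ps{x}[x^{-1}]$, the ring of power series with all variables inverted. We also require
\[
c_i+\ell_i(n)\notin-\N\qquad\text{for all }i\in I,\ n\in\Omega,
\]
so that $w$ is finite and non-zero on $\Omega$. Since $C\cap\Z^d\subseteq\Omega$, it follows that
\begin{equation}\label{eq:pos}
c_i\in\Z\quad\Longrightarrow\quad c_i\ge1\ \text{ and }\ \ell_i\ge0\text{ on }C.
\end{equation}

\begin{rem}
Series in which some Pochhammer symbols vanish are covered as well. A bottom parameter $c\in\Z_{>0}$ restricts the sum to $\ell(n)\ge1-c$. A top parameter $c\in-\N$ is turned into such a bottom parameter by $(c)_m=(-1)^m/(1-c)_{-m}$. If the resulting cone has dimension less than $d$, the series splits into finitely many parts, supported on translates of the span of the cone. Each non-zero part is a monomial times a hypergeometric series in fewer variables. Each is obtained from the whole by applying a polynomial in the operators $x_j\partial/\partial x_j$. So the whole is algebraic, or rational, exactly when every part is.
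\end{rem}

Three definitions enter the criterion. The first deals with irrational parameters by means of the identities
\begin{equation}\label{eq:rules}
(c)_{gm}=g^{gm}\prod_{j=0}^{g-1}\Big(\frac{c+j}{g}\Big)_m,\qquad (c)_{-m}=\frac{(-1)^m}{(1-c)_m},\qquad (c+1)_m=\frac{c+m}{c}\,(c)_m .
\end{equation}
Apply the first two to the factors of $w$ with $c_i\notin\Q$, until their linear forms are primitive and any two of these forms are equal or linearly independent. Then use the third to cancel top against bottom factors with the same form and with irrational parameters congruent modulo $\Z$, as long as this is possible. The outcome is
\begin{equation}\label{eq:normal}
P(n)w(n)=\rho^n\,R(n)\,w_{\rm irr}(n)\,w_{\rm rat}(n).
\end{equation}
Here $\rho\in(\Q^\times)^d$, the product $w_{\rm rat}$ consists of the factors of $w$ with rational parameters, and $w_{\rm irr}$ consists of the uncancelled irrational factors. The denominator of the rational function $R$ is a product of factors $\ell+c$, with $\ell$ an integral linear form and $c\notin\Q$.

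\begin{defi}
The irrational parameters of $F$ are \emph{removable} if $w_{\rm irr}$ is the empty product and $R$ is a polynomial. We then put $F^*(x)=\sum_{n\in\Omega}R(n)w_{\rm rat}(n)x^n$, so that $F(x)=F^*(\rho_1x_1,\dots,\rho_dx_d)$.
\end{defi}

\begin{defi}\label{def:christol}
Let all $c_i$ be rational. A pair $(z,\lambda)\in\Q^d\times\Z$ is \emph{admissible} if $\lambda$ is coprime to the denominators of all $z_j$ and all $c_i$. Writing $\{\cdot\}$ for the fractional part, put
\[
\fr{y}_\lambda=\begin{cases}\{\lambda y\}&y\in\Q\setminus\Z,\\ 1&y\in\Z_{>0},\\ 0&y\in-\N,\end{cases}
\qquad\quad
\xi_\lambda(z)=\sum_{i\in I}\eps_i\big(\fr{\ell_i(z)+c_i}_\lambda-\fr{c_i}_\lambda\big).
\]
We say that $F$ satisfies the \emph{Christol condition} if $\ord_zP+\xi_\lambda(z)\ge0$ for all admissible $(z,\lambda)$. Here $\ord_zP$ is the order of vanishing of $P$ at $z$.
\end{defi}

\begin{defi}
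The \emph{height} of a face $\tau$ of $C$ is
\[
h(\tau)=-\sum_{i\,:\ c_i\in\Z,\ \ell_i|_\tau\neq0}\eps_i .
\]
\end{defi}

For $\Omega=\N^d$ the faces correspond to the subsets $J\subseteq\{1,\dots,d\}$, and the heights are the numbers $h(J)$ of the introduction.

\begin{thm}\label{thm:main}
A hypergeometric series $F$ is algebraic over $\C(x)$ if and only if the following four conditions hold:
\begin{enumerate}[(a)]
\item the irrational parameters of $F$ are removable;
\item $F^*$ is balanced, that is, $\sum_{c_i\in\Q}\eps_i\ell_i=0$;
\item $F^*$ satisfies the Christol condition;
\item $h(\tau)\le\dim\tau$ for every non-zero face $\tau$ of $C$, including $C$ itself.
\end{enumerate}
It is a rational function if and only if (a)--(c) hold and all inequalities in (d) hold strictly. When the parameters and the coefficients of $P$ are algebraic numbers, all these conditions can be decided by an algorithm.
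\end{thm}

\begin{rem}
For $d=1$ the theorem answers the question of Theorem~\ref{thm:FY}, and interlacing appears as follows. If no $\ell_i(z)+c_i$ is an integer, then $\xi_\lambda(z)+\xi_{-\lambda}(z)=h(C)$. Hence (c) and (d) confine the generic values of the step functions $\xi_\lambda$ to $\{0,1,\dots,d\}$. For $d=1$ only two values remain, so the jumps caused by top and by bottom parameters must alternate.
\end{rem}

For the classical families, Eisenstein's necessary condition turns out to be sufficient, whether or not the associated system is irreducible.

\begin{cor}
Let
\[
F=\sum_{n\in\N^d}P(n)\,\frac{\prod_i(a_i)_{A_i(n)}}{\prod_j(b_j)_{B_j(n)}}\,\frac{x^n}{n_1!\cdots n_d!}
\]
be a balanced hypergeometric series with $a_i\in\Q$, $b_j\in\Q\setminus\Z$ and $P$ defined over $\Q$. Then $F$ is algebraic if and only if it is almost integral.
\end{cor}
\begin{proof}
The only integral bottom parameters come from the $n_j!$, so (d) holds. By Proposition~\ref{prop:christol} below, (c) is equivalent to almost integrality.
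\end{proof}

We also obtain the theorem of Rodriguez Villegas in any number of variables.

\begin{cor}\label{cor:fact}
Let $A_i,B_j$ be non-zero linear forms with coefficients in $\N$ such that $\sum A_i=\sum B_j$, and let $u(n)=\prod_iA_i(n)!/\prod_jB_j(n)!$. Then $\sum_{n\in\N^d}u(n)x^n$ is algebraic if and only if all $u(n)$ are integers and $h(J)\le|J|$ for all $J\ne\emptyset$. It is rational if and only if all $u(n)$ are integers and $h(J)<|J|$ for all $J\neq\emptyset$.
\end{cor}
\begin{proof}
Integrality implies (c) by Proposition~\ref{prop:christol}. Conversely, if no $\ell_i(z)$ is an integer, then $\xi_{-1}(z)=\sum\lfloor A_i(z)\rfloor-\sum\lfloor B_j(z)\rfloor$. The right-hand side takes each of its values on an open subset of $\R^d$, so (c) forces it to be non-negative everywhere. Legendre's formula then gives $u(n)\in\Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

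We first deduce the theorem from the auxiliary statements and then prove those. We write $\theta_j=x_j\partial/\partial x_j$ and $\theta=(\theta_1,\dots,\theta_d)$. Unit vectors are denoted by $e_j$, and $s=(s_1,\dots,s_d)$ are the arguments of $P$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be algebraic. Proposition~\ref{prop:nec} gives (a), (b) and $h(C)\le d$, with strict inequality if $F$ is rational. Applying it to the slices provided by Lemma~\ref{lem:slice} gives the corresponding inequality for every non-zero face.

For the rest of both implications we may therefore assume (a), (b) and $F=F^*$. Write $P=\sum_{j=1}^m\omega_jP_j$, where $0\ne P_j\in\Q[s]$ and the $\omega_j\in\C$ are linearly independent over $\Q$. Accordingly $F=\sum\omega_jF_j$. The vectors $(\sigma\omega_1,\dots,\sigma\omega_m)$ with $\sigma\in\operatorname{Aut}(\C)$ span $\C^m$. Letting $\sigma$ act on coefficients, we see that $F$ is algebraic, or rational, exactly when all $F_j$ are. Also $\ord_zP=\min_j\ord_zP_j$ for $z\in\Q^d$. So we may assume that $P\in\Q[s]$.

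By Proposition~\ref{prop:christol}, condition (c) now says that $F$ is almost integral. It is thus necessary, by Theorem~\ref{thm:eis}. Sufficiency is Proposition~\ref{prop:suff}. Finally, (a), (b) and (d) are finite computations, and (c) is decidable by Proposition~\ref{prop:christol}.
\end{proof}

For a rational polyhedron $\Pi'\subseteq\Pi$, let $F_{\Pi'}$ be the part of $F$ supported on $\Pi'$. We call it a \emph{$\tau$-slice} if the recession cone of $\Pi'$ is the face $\tau$ of $C$ and $\Pi'$ lies in a translate of the linear span $\R\tau$.

\begin{lem}\label{lem:slice}
Let $\tau$ be a face of $C$.
\begin{enumerate}[(i)]
\item If $\Pi'$ has recession cone $\tau$, then $F_{\Pi'}$ is a finite sum of $\tau$-slices.
\item A non-zero $\tau$-slice is a monomial times a hypergeometric series in $\dim\tau$ variables. This series has cone $\tau$ and the same heights as $F$ on the faces of $\tau$.
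\item If $F$ is algebraic (rational), then some non-zero $\tau$-slice is algebraic (rational).
\end{enumerate}
\end{lem}
\begin{proof}
(i) The image of $\Pi'$ in $\R^d/\R\tau$ is bounded, so it contains finitely many points of the image of $\Z^d$.

(ii) Choose $n_0\in\Pi'\cap\Z^d$ and a basis of $\Z^d\cap\R\tau$. Then use $(c)_{\ell(n_0+n)}=(c)_{\ell(n_0)}\,(c+\ell(n_0))_{\ell(n)}$.

(iii) By (ii) and induction along a chain of faces, we may assume that $\tau$ is a facet. Grade $F$ by an integral linear form which is non-negative on $C$ and has kernel $\R\tau$. The degrees are bounded below and the homogeneous components are $\tau$-slices. The lowest non-zero component is a root of the initial form of a polynomial equation for $F$. This initial form is linear if the equation is.
\end{proof}

The necessary conditions come from series in one variable. For $f\in\C(\!(t)\!)$, let $M_f$ be the differential module over $\C(t)$ generated by $f$. The next lemma is a variant of the bounds in \cite[\S2]{HKM}.

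\begin{lem}\label{lem:diag}
Let $G=\sum u(n)x^n\in\C\ps{x}[x^{-1}]$ be algebraic, let $n_0\in\Z^d$, and let $v\in\Z_{>0}^d$ be primitive. Put $f=\sum_{k\in\Z}u(n_0+kv)t^k$. Then $M_f$ is finite-dimensional and regular singular with rational exponents, and its local monodromies have Jordan blocks of size at most $d$. If $G$ is rational, the blocks of every non-trivial simple subquotient of $M_f$ have size at most $d-1$.
\end{lem}
\begin{proof}
After multiplying by a monomial we may assume $G\in\C\ps x$. By Artin and Mazur~\cite{AM} there is an \'etale morphism $U\to\mathbb A^d$ with a holomorphic section near $0$, along which some regular function on $U$ pulls back to $G$. Let $T_t=\{x\in\mathbb G_m^d:x^v=t\}$, and let $U_t$ be its preimage in $U$, which is smooth of dimension $d-1$. For small $t\neq0$, the value $f(t)$ is the mean of $x^{-n_0}G$ over a compact $(d-1)$-torus in $T_t$ close to the origin. This torus lifts to $U_t$, so $f$ is a period of a class in $H^{d-1}_{\rm dR}(U_t)$. Hence $M_f$ is a subquotient of this Gauss--Manin connection, and Theorem~\ref{thm:mono} applies.

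If $G$ is rational, we can take $U$ open in $\mathbb A^d$. For generic $t$, the complement $Y_t=T_t\setminus U_t$ has dimension at most $d-2$. The dual of $H^{d-1}(U_t)$ is the middle term of the exact sequence
\[
H_c^{d-2}(Y_t)\to H_c^{d-1}(U_t)\to H_c^{d-1}(T_t).
\]
The last term is a constant local system, because $v$ is primitive. Stratify $Y_t$ by smooth varieties. Every simple subquotient of the first term occurs in the compactly supported cohomology of a stratum. By Poincar\'e duality and Theorem~\ref{thm:mono}, its blocks have size at most $d-1$.
\end{proof}

\begin{lem}\label{lem:sub}
Let $H$ be as in Theorem~\ref{thm:hyp}, with $\alpha_i,\beta_j\notin-\N$, and put $\varpi(k)=\rho^k\prod(\alpha_i)_k/\prod(\beta_j)_k$. Suppose that the $k$-th coefficient of $f\in\C(\!(t)\!)$ is $R_0(k)\varpi(k)$ for all large $k$, where $R_0$ is a non-zero rational function. Then $\C(t)\otimes\mathcal D/\mathcal DH$ is a subquotient of $M_f$. If all $\alpha_i,\beta_j$ are rational and $R_0$ has a pole at $z\notin\Q$, then so is $\C(t)\,t^z$.
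\end{lem}
\begin{proof}
Modulo Laurent polynomials, the series with coefficients $R_1(k)\varpi(k)$, $R_1\in\C(k)$, form a $\mathcal D$-module. We identify it with $\C(k)$, on which $\theta$ acts as multiplication by $k$. The submodule $\mathcal D\cdot R_0$ is a quotient of $\mathcal Df$. The submodule $\mathcal D\cdot1$ is a non-zero quotient of the simple module $\mathcal D/\mathcal DH$, hence isomorphic to it. Both submodules contain the numerator of $R_0$, so $\mathcal D\cdot1\subseteq\mathcal D\cdot R_0$.

In the second situation, the functions without poles in $z+\Z$ form a submodule $\mathcal N$. Some polynomial multiple of $R_0$ has a simple pole at $z$ and no other pole. It is non-zero modulo $\mathcal N$ and is killed there by $\theta-z$. So it generates a copy of the simple module $\C[t^{\pm1}]t^z$. In both cases it remains to tensor with $\C(t)$.
\end{proof}

\begin{prop}\label{prop:nec}
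If $F$ is algebraic, then (a) and (b) hold and $h(C)\le d$. If $F$ is rational, then $h(C)<d$.
\end{prop}
\begin{proof}
We use \eqref{eq:normal}. Choose a primitive $v$ in the interior of $C$ on which none of the linear forms occurring in \eqref{eq:normal} vanishes. We also ask that
\begin{equation}\label{eq:generic}
c\,\ell'(v)-c'\ell(v)\notin\Q
\end{equation}
for any two factors $(c)_\ell$ and $(c')_{\ell'}$ of $w_{\rm irr}$ with $\ell\ne\ell'$. The vectors violating \eqref{eq:generic} form a subspace of $\Q^d$. It is proper, since it contains no vector with $\ell(v)=0$ and $\ell'(v)=1$. So such a $v$ exists.

Let $n_0\in\Omega$ satisfy $R(n_0)\neq0$, and form $f$ from $F$ as in Lemma~\ref{lem:diag}. By \eqref{eq:rules}, a factor $(c)_{\ell(n_0+kv)}$ with $m=\ell(v)$ splits into $|m|$ Pochhammer symbols in $k$, up to a constant and an exponential. They stay on the side of the original factor if $m>0$ and change sides if $m<0$. Their parameters are not in $-\N$, and they represent the classes of $(c+\Z)/m$ modulo $\Z$. Cancel top against bottom parameters that are congruent modulo $\Z$. This brings $f$ into the form of Lemma~\ref{lem:sub}. By Lemma~\ref{lem:diag} and Theorem~\ref{thm:hyp}, the remaining parameters are rational and there are as many at the top as at the bottom.

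No parameter coming from $w_{\rm irr}$ can have been cancelled. For two factors with the same form this holds by the construction of $w_{\rm irr}$, and for different forms it holds by \eqref{eq:generic}. Hence $w_{\rm irr}$ is empty. Counting parameters now gives $\sum_{c_i\in\Q}\eps_i\ell_i(v)=0$. The permitted vectors $v$ span $\Q^d$, so the sum of linear forms in (b) is zero.

Suppose that the denominator of $R$, in lowest terms, has a factor $\ell+c$. As $\Omega$ is Zariski dense, we can choose $n_0$ so that the line $n_0+\C v$ meets the hyperplane $\ell+c=0$ outside the zero set of the numerator. Then $R(n_0+kv)$ has a pole at the irrational number $z=-(c+\ell(n_0))/\ell(v)$. The cancellations above only introduce rational zeros and poles. By Lemma~\ref{lem:sub}, $M_f$ has an irrational exponent, contrary to Lemma~\ref{lem:diag}. This proves (a) and (b).

Finally, a factor of $w$ contributes an integral parameter if and only if $c_i\in\Z$. It then contributes exactly one, on its own side, since $\ell_i(v)>0$ by \eqref{eq:pos}. We may assume $h(C)>0$. Then exactly $h(C)$ of the $\beta_j$ are integers and no $\alpha_i$ is. The simple module defined by $H$ therefore has non-trivial monodromy at $\infty$ and a Jordan block of size $h(C)$ at $0$. Lemma~\ref{lem:diag} gives both bounds.
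\end{proof}

We next extend Christol's criterion to the series \eqref{eq:F}.

\begin{prop}\label{prop:christol}
Let $F$ be balanced, with rational parameters and $P\in\Q[s]$. Then $F$ is almost integral if and only if it satisfies the Christol condition. This condition is decidable.
\end{prop}
\begin{proof}
Let $N$ be a common denominator of the $c_i$. For $q\ge1$ coprime to $N$, choose $\lambda$ with $\lambda q\equiv1\pmod N$ and put
\[
\Delta_q(n)=\sum_{i}\eps_i\left(\Big\lceil\frac{\ell_i(n)+c_i}{q}-\lambda c_i\Big\rceil-\Big\lceil\frac{c_i}{q}-\lambda c_i\Big\rceil\right),\qquad n\in\Z^d .
\]
This does not depend on the choice of $\lambda$. As $F$ is balanced, it depends only on $n$ modulo $q$. For $j\in\Z$, the numerator of $c_i+j$ is divisible by $q$ exactly when $(c_i+j)/q\in\lambda c_i+\Z$. Counting such $j$ gives
\begin{equation}\label{eq:val}
v_p(w(n))=\sum_{k\ge1}\Delta_{p^k}(n)\qquad(n\in\Omega,\ p\nmid N).
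\end{equation}

Now let $(z,\lambda)$ be admissible and let $t\in-\lambda z+\Z^d$. Let $q$ be large, with $\lambda q\equiv1$ modulo the least common denominator of $z$ and the $c_i$. (We take $N$ to be the least common denominator of the $c_i$.) Then $n=z+qt$ lies in $\Z^d$. With $y=\ell_i(z)+c_i$, the first ceiling in $\Delta_q(n)$ is
\[
\big\lceil\ell_i(t+\lambda z)-\lambda y+y/q\big\rceil=\ell_i(t+\lambda z)-\lambda y+\fr y_\lambda=\ell_i(t)-\lambda c_i+\fr y_\lambda,
\]
and the second is $-\lambda c_i+\fr{c_i}_\lambda$. Summing over $i$, we find
\begin{equation}\label{eq:key}
\Delta_q(z+qt)=\xi_\lambda(z)\qquad\text{for all large $q$ in this progression.}
\end{equation}

\emph{Almost integrality implies the Christol condition.} Given $(z,\lambda)$, choose $t\in-\lambda z+\Z^d$ in the interior of $C$ such that the lowest homogeneous part of $P(z+s)$ does not vanish at $s=t$. Let $q=p$ be a large prime in the progression. Then $n=z+pt\in\Omega$ and $v_p(P(n))=\ord_zP$. The numbers $c_i+j$ occurring in $w(n)$ are non-zero and of size $O(p)$, so none is divisible by $p^2$. Thus only $k=1$ contributes to \eqref{eq:val}, and $0\le v_p(P(n)w(n))=\ord_zP+\xi_\lambda(z)$.

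\emph{A finite condition.} For $m\ge1$ let
\[
E_m=\{(n,q)\in\N^{d+1}:\ \gcd(q,N)=1,\ \ n_1,\dots,n_d<q,\ \ \Delta_q(n)=-m\}.
\]
Fix the class of $q$ modulo $N$, and with it $\lambda$. For $0\le n_j<q$ the ceilings in $\Delta_q(n)$ are bounded, and prescribing their values amounts to linear inequalities in $(n,q)$. So $E_m$ is empty beyond an explicit $m$, and each $E_m$ is definable in Presburger arithmetic. By the theorem of Ginsburg and Spanier~\cite{GS}, one can compute a representation of $E_m$ as a finite union of sets
\[
E=(n^{(0)},q_0)+\N\,(n^{(1)},q_1)+\dots+\N\,(n^{(b)},q_b)
\]
with non-zero vectors $(n^{(a)},q_a)\in\N^{d+1}$. The inequalities $n_j<q$ force all $q_a$ to be positive. Discard the sets $E$ with $b=0$ or $\gcd(q_0,\dots,q_b)>1$; in these, $q$ is never a power of a large prime. For each remaining $E$ put $t_E=n^{(1)}/q_1$, and let $Z_E\subseteq\Q^d$ be the affine hull of the points $n-qt_E$ with $(n,q)\in E$. Writing $\ord_ZP=\min_{z\in Z}\ord_zP$, consider the decidable condition
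\begin{equation}\label{eq:finite}
\ord_{Z_E}P\ge m\qquad\text{for all $m$ and all remaining sets $E$ of }E_m .
\end{equation}

\emph{The Christol condition implies \eqref{eq:finite}.} Let $(n,q)\in E$ with $\gcd(q,q_1)=1$. Such points exist, because $\gcd(q_0,\dots,q_b)=1$. They are stable under adding any of the vectors $q_1\cdot(n^{(a)},q_a)$, $a\geq1$. Hence the corresponding points $z=n-qt_E$ are Zariski dense in $Z_E$. Choose $\lambda$ with $\lambda q\equiv1\pmod{Nq_1}$. Then $(z,\lambda)$ is admissible and $t_E+\lambda z\in\Z^d$. Moreover $(z+q't_E,q')\in E$ for all $q'\in q+Nq_1\N$. By \eqref{eq:key} we get $\xi_\lambda(z)=-m$, and so $\ord_zP\ge m$. By density this holds on all of $Z_E$.

\emph{Condition \eqref{eq:finite} implies almost integrality.} Let $\mathcal Z$ consist of $\Q^d$ and all non-empty intersections of the spaces $Z_E$. Say that $n$ lies on $Z$ modulo $p^k$ if it is congruent modulo $p^k$ to a $p$-integral point of $Z$. Fix integral equations for all $Z\in\mathcal Z$, and let $p$ divide no non-zero minor of their combined augmented matrix. Then a solution modulo $p^k$ of any subsystem lifts to a $p$-integral solution. Hence for $n\in\Omega$ there is a smallest $Z_k\in\mathcal Z$ on which $n$ lies modulo $p^k$, and $Z_1\subseteq Z_2\subseteq\cdots$.

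If $\Delta_{p^k}(n)=-m<0$ and $p$ is large, then $(n\bmod p^k,\,p^k)$ belongs to a remaining set $E$ of $E_m$, and $t_E$ is $p$-integral. So $n$ lies on $Z_E$ modulo $p^k$, which means that $Z_k\subseteq Z_E$. By \eqref{eq:finite},
\begin{equation}\label{eq:level}
\ord_{Z_k}P+\Delta_{p^k}(n)\ge0\qquad\text{for all }k\geq 1.
\end{equation}
Choose affine coordinates $y_1,\dots,y_d$ over $\Q$ such that $Z_k=\{y_1=\dots=y_{r_k}=0\}$ for all $k$. Since $\mathcal Z$ contains only finitely many chains, finitely many coordinate systems suffice. So for $p$ beyond a bound independent of $n$, the $y_j$ have $p$-integral coefficients, and so does $P$ as a polynomial in $y$. We have $v_p(y_j(n))\ge\#\{k:r_k\ge j\}$. Every monomial $y^\alpha$ occurring in $P$ satisfies $\alpha_1+\dots+\alpha_{r_k}\ge\ord_{Z_k}P$ for all $k$. Therefore $v_p(P(n))\ge\sum_k\ord_{Z_k}P$. Together with \eqref{eq:val} and \eqref{eq:level}, this gives $v_p(P(n)w(n))\ge0$.
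\end{proof}

We turn to sufficiency. The plan is to find a polynomial $Q$ for which $Q(\theta)F$ satisfies an isotrivial differential equation up to slices, and then to integrate.

Let the parameters be rational, and regard $w(s)=\prod_i(\Gamma(\ell_i(s)+c_i)/\Gamma(c_i))^{\eps_i}$ as a meromorphic function on $\C^d$. The space $\mathcal M=\Q(s)\,w(s)$ is a module over $\Q[x^{\pm1}][\theta]$ through
\[
(\theta_ju)(s)=s_j\,u(s),\qquad (x_ju)(s)=u(s-e_j).
\]
This mirrors the action of the operators on the coefficients of a series.

\begin{prop}\label{prop:hodge}
Let $F$ be balanced, with rational parameters and $P\in\Q[s]$. Assume the Christol condition and $h(C)\le d$, and put $\delta=\theta_1+\dots+\theta_d$. Then there are a product $Q(s)$ of factors $\ell_i(s)+c_i+j$, $j\in\Z$, and a non-zero isotrivial operator $L\in\Z[x][\delta]$ such that
\[
L(PQw)=0\quad\text{in }\mathcal M .
\]
If $h(C)<d$, then $L$ can be taken in $\Z[x]$.
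\end{prop}
\begin{proof}
\emph{Step 1: a family of hypersurfaces.} Let $(m_\nu,\gamma_\nu)$, $1\le\nu\le r$, be the following list of $r=|I|+d+2$ pairs, each consisting of a linear form and a rational number:
\begin{itemize}
\item $(\ell_i,c_i)$ for each top parameter, and $(-\ell_i,1-c_i)$ for each bottom parameter;
\item $(s_j,1)$ for $j=1,\dots,d$;
\item $(0,\gamma_{r-1})$ and $(0,\gamma_r)$, where $0<\gamma_{r-1},\gamma_r<1$ are chosen so that $\sum_\nu\gamma_\nu\in\Z$.
\end{itemize}
Put $a_j=(m_\nu(e_j))_\nu\in\Z^r$. As $F$ is balanced, $\deg a_j=1$. Let $\sigma_j=\prod_{\eps_i=-1}(-1)^{\ell_i(e_j)}$. We use Theorem~\ref{thm:bat} with
\[
\Lambda=\Z^r+\Z\gamma,\qquad A=\{e_1,\dots,e_r,a_1,\dots,a_d\},\qquad f=-\sum_{\nu=1}^rX_\nu+\sum_{j=1}^d\sigma_jx_jX^{a_j}.
\]
A generic polynomial supported on $A$ takes this form after rescaling the $X_\nu$, so $f$ is non-degenerate for generic $x$. The Gauss--Manin derivative along $\theta_j$ is $\nabla_j=\theta_j+\sigma_jx_jX^{a_j}$. In what follows, $\lambda$ ranges over the integers coprime to the denominators of all $\gamma_\nu$. A subscript $\lambda$ denotes the eigenspace of $\operatorname{Hom}(\Lambda/\Z^r,\C^\times)$ belonging to the class $\lambda\gamma+\Z^r$.

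\emph{Step 2: degrees of interior points.} Let $\mu(\lambda)$ be the least degree of a point $v\in\lambda\gamma+\Z^r$ interior to $K$. We claim that
\begin{equation}\label{eq:mu}
\mu(\lambda)+\mu(-\lambda)\ge r+d-h(C).
\end{equation}
An interior point $v$ is a combination of all $e_\nu$ and all $a_j$ with positive coefficients. So there is $t\in\R_{<0}^d$ with $v_\nu+m_\nu(t)>0$ for all $\nu$. These conditions are open. We may thus assume that $t=\lambda z$, where $(z,\lambda)$ is admissible, $P(z)\neq0$, and no $y_i=\ell_i(z)+c_i$ is an integer. The Christol condition gives $\xi_\lambda(z)\ge0$.

A positive number is at least its fractional part. Hence $v_\nu+m_\nu(t)$ is at least $\{\lambda y_i\}$ if $\nu$ comes from a top parameter $c_i$, and at least $1-\{\lambda y_i\}$ if it comes from a bottom parameter. The forms $m_\nu$ of these two kinds add up to zero. For the pair $(s_j,1)$, the coordinate $v_\nu$ is an integer greater than $-t_j>0$, so $v_\nu\geq1$. For the last two pairs, $v_\nu\ge\{\lambda\gamma_\nu\}$. If $b$ is the number of bottom parameters, we obtain
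\[
\deg v\ \ge\ b+\xi_\lambda(z)+\sum_i\eps_i\fr{c_i}_\lambda+d+\{\lambda\gamma_{r-1}\}+\{\lambda\gamma_r\}.
\]
Now $\fr{c_i}_\lambda+\fr{c_i}_{-\lambda}$ is $2$ if $c_i\in\Z$, by \eqref{eq:pos}, and is $1$ otherwise. Dropping the terms $\xi$ and adding the bounds for $\lambda$ and $-\lambda$ gives
\[
\mu(\lambda)+\mu(-\lambda)\ge2b+(|I|-2b)-h(C)+2d+2,
\]
which is \eqref{eq:mu}.

\emph{Step 3: finite monodromy.} Let $\mathcal H_\lambda(q)$ and $\mathcal H^\circ_\lambda(q)$ be the Hilbert series of $S_\lambda$ and $S^\circ_\lambda$. Stanley's reciprocity theorem for rational cones \cite{Stanley} gives $\mathcal H_\lambda(1/q)=(-1)^r\mathcal H^\circ_{-\lambda}(q)$. So the rational function $\mathcal H_\lambda$ has degree $-\mu(-\lambda)$. The $f_\nu$ are invariant, have degree one and form a regular sequence. Hence $S_\lambda/\sum f_\nu S_\lambda$ has Hilbert series $(1-q)^r\mathcal H_\lambda(q)$, a polynomial of degree $r-\mu(-\lambda)$. The operator $D_\nu$ is multiplication by $f_\nu$ plus an operator preserving degrees. Lowering degrees step by step, we see that $S_\lambda/\sum D_\nu S_\lambda$ is spanned by monomials of degree at most $r-\mu(-\lambda)$. By Theorem~\ref{thm:bat}(i),
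\[
H^{r-1}(T,Y)_\lambda\subseteq\Fil^{\mu(-\lambda)-1}.
\]

Over a dense open set of values of $x$, the spaces $W=W_{r-2}H^{r-1}(T,Y)$ form a polarizable variation of pure Hodge structures of weight $r-2$, with an invariant lattice. Indeed, $W$ is a quotient of $H^{r-2}$ of a smooth projective compactification of $Y$ \cite{Deligne}. Complex conjugation exchanges $W_\lambda$ and $W_{-\lambda}$. So every Hodge type $(\alpha,\beta)$ occurring in $W_\lambda$ satisfies
\[
\alpha\ge\mu(-\lambda)-1,\qquad\beta\ge\mu(\lambda)-1,\qquad\alpha+\beta=r-2 .
\]
By \eqref{eq:mu}, no type occurs if $h(C)<d$, and at most one occurs if $h(C)=d$. The Hermitian form given by the polarization is therefore definite on each $W_\lambda$, and the monodromy of $W_\lambda$ is bounded. The characters $\lambda\gamma$ form a Galois orbit, so $\sum_\lambda W_\lambda$ is defined over $\Q$. Its monodromy is bounded and preserves a lattice, hence is finite. The Gauss--Manin connection is regular singular. We conclude that the image $\mathcal I$ of $S_1^\circ$ in $S_1/\sum D_\nu S_1$, formed with coefficients in $\C(x)$, is isotrivial, and that it is zero if $h(C)<d$. Both statements also hold with coefficients in $\Q(x)$, since they are unaffected by extension of constants. We use these coefficients from now on.

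\emph{Step 4: return to $w$.} For $v\in\gamma+\Z^r$ put
\[
w_v(s)=w(s)\prod_\nu\big(m_\nu(s)+\gamma_\nu\big)_{v_\nu-\gamma_\nu}\in\mathcal M .
\]
By the reflection formula, $w_v$ equals
\[
\prod_{\eps_i=-1}\sin\pi(\ell_i(s)+c_i)\cdot\frac{\prod_\nu\Gamma(m_\nu(s)+v_\nu)}{\prod_j\Gamma(s_j+1)}
\]
up to a constant independent of $v$. Hence
\[
w_{v+e_\nu}=(m_\nu(s)+v_\nu)\,w_v,\qquad \sigma_jx_j\,w_{v+a_j}=s_j\,w_v .
\]
Let $\phi$ be the $\Q[x^{\pm1}]$-linear map with $\phi(X^v)=w_v$. The second relation says that $\phi\circ\nabla_j=\theta_j\circ\phi$. The two relations together show that $\phi$ kills
\[
D_\nu X^v=v_\nu X^v-X^{v+e_\nu}+\sum_jm_\nu(e_j)\,\sigma_jx_jX^{v+a_j}.
\]
So $\phi$ induces a map of differential modules $\mathcal I\to\Q(x)\otimes_{\Q[x^{\pm1}]}\mathcal M$.

Choose $v\in\gamma+\N^r$ with all coordinates positive, leaving the last $d+2$ coordinates of $\gamma$ unchanged. Then $v$ is interior to $K$, and $w_v=\pm Qw$ with $Q$ of the required shape. The class of $P(\nabla)X^v$ lies in $\mathcal I$ and maps to $\pm PQw$. Let $L\in\Q(x)[\delta]$ be a non-zero operator of least order annihilating this class. It is isotrivial because $\mathcal I$ is, and it has order zero if $\mathcal I=0$. After multiplying $L$ on the left by a suitable non-zero polynomial, it lies in $\Z[x][\delta]$ and annihilates $PQw$ in $\mathcal M$ itself.
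\end{proof}

The following lemma carries out the integration.

\begin{lem}\label{lem:int}
Let $\delta=\ell(\theta)$ for a primitive integral linear form $\ell$, and let $L\in\Z[x][\delta]$ be non-zero and isotrivial. Let $G\in\Q\ps x[x^{-1}]$ be almost integral, and suppose that $g=LG$ is algebraic. Then $Ly=g$ for some $y\in\Q(x,g)$.
\end{lem}
\begin{proof}
We may assume that $L$ has order $m\ge1$. The field $\K=\Q(x,g)$, with basis $1,g,\dots,g^{e-1}$, is an isotrivial differential module over $(\Q(x),\delta)$. Form the differential module
\[
V=\K\oplus\Q(x)b_0\oplus\dots\oplus\Q(x)b_{m-1},
\]
where $\delta b_j=b_{j+1}$ for $j<m-1$, and $\delta b_{m-1}$ is determined by $Lb_0=g$. The quotient $V/\K$ is isotrivial.

We first show that the $p$-curvature of $V$ vanishes for almost all $p$. For such $p$, the matrix of $\delta$ in the chosen basis defines modules $\K_p\subseteq V_p$ over $\mathbb F_p(x)$. Sending $g^j$ and $b_j$ to the reductions of the series $g^j$ and $\delta^jG$ gives a linear map
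\[
\mathrm{ev}\colon V_p\to\operatorname{Frac}\mathbb F_p\ps x
\]
which commutes with $\delta$. The $p$-curvature $\psi=\delta^p-\delta$ vanishes on the target of $\mathrm{ev}$. It also vanishes on $V_p/\K_p$, since $V/\K$ is isotrivial. Hence $\psi(V_p)\subseteq\K_p\cap\ker(\mathrm{ev})$. Now $\K$ embeds in $\Q(\!(x_1)\!)\cdots(\!(x_d)\!)$, so $\Q$ is algebraically closed in $\K$. The irreducible polynomial relating $x$ and $g$ is therefore absolutely irreducible. By the Bertini--Noether theorem it stays irreducible, of the same degree $e$ in $g$, modulo almost all $p$. Then $\mathrm{ev}$ is injective on $\K_p$, and $\psi=0$ on $V_p$.

Next we show that $V$ is isotrivial. Choose monomial coordinates $\eta_1,\dots,\eta_{d-1},t$ with $\delta=t\,\partial/\partial t$. Choose a finite extension $\K'$ of $\Q(x)$ over which $\K$ and $V/\K$ have horizontal bases. In a corresponding basis of $\K'\otimes V$, the matrix of $\delta$ is $\left(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\right)$. All these data are defined on a finite \'etale cover $\mathcal X$ of an affine open set in $(\eta,t)$-space. We view $\mathcal X$ as a family of smooth affine curves $\mathcal X_\eta$.

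For $\eta\in\Q^{d-1}$ outside a proper closed subset, the specialization $V_\eta$ is a module over $\Q(t)$ with vanishing $p$-curvature for almost all $p$. It is an extension of isotrivial modules, so the identity component of its Galois group is unipotent. By Theorem~\ref{thm:bost}, $V_\eta$ is isotrivial. Thus the entries of $B\,\mathrm dt/t$ have algebraic primitives on $\mathcal X_\eta$, and taking traces shows that they are exact on $\mathcal X_\eta$. Over a dense open set of values of $\eta$, the spaces $H^1_{\rm dR}(\mathcal X_\eta)$ are the fibres of a vector bundle, the relative de Rham cohomology \cite[\S8]{Katz70}. The entries of $B\,\mathrm dt/t$ define sections of it which vanish on a Zariski dense set, hence identically. So $B=\delta B'$ for a matrix $B'$ over $\K'$, and $\K'\otimes V$ has a horizontal basis.

It follows that there is a projection $\K'\otimes V\to\K'\otimes\K$ commuting with $\delta$. Its normalized trace is a projection $V\to\K$ commuting with $\delta$. The image $y$ of $b_0$ satisfies $Ly=g$.
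\end{proof}

\begin{prop}\label{prop:suff}
Let $F$ be balanced and almost integral, with rational parameters and $P\in\Q[s]$. If $h(\tau)\le\dim\tau$ for all non-zero faces $\tau$ of $C$, then $F$ is algebraic. If all these inequalities are strict, then $F$ is rational.
\end{prop}
\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial. Statements in square brackets refer to the case of strict inequalities. Slices along proper faces inherit the hypotheses. So by Lemma~\ref{lem:slice}(i),(ii),
\begin{equation}\label{eq:bdry}
\begin{gathered}
F_{\Pi'}\text{ is algebraic [rational] whenever}\\
\text{the recession cone of $\Pi'\subseteq\Pi$ is a proper face of $C$.}
\end{gathered}
\end{equation}
The Christol condition holds by Proposition~\ref{prop:christol}. Let $Q$ and $L$ be given by Proposition~\ref{prop:hodge}.

\emph{Step 1: $G=Q(\theta)F$ is algebraic [rational].} Write $L=\sum_kx^kL_k(\theta)$, a finite sum, and let $\Omega_0=\bigcap_k(\Omega+k)$. For $n\in\Omega_0$, the coefficient of $x^n$ in $LG$ is the value at $n$ of $L(PQw)$, which is zero. Hence
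\[
LG=\sum_kx^kL_k(\theta)Q(\theta)\sum_{n\in\Omega\setminus(\Omega_0-k)}P(n)w(n)x^n .
\]
Let $\Pi$ be defined by inequalities $\varphi_a\ge\beta_a$, with non-zero integral forms $\varphi_a$ and integers $\beta_a$. Then $\Omega_0-k$ is defined by inequalities $\varphi_a\ge\beta_a'$ with $\beta'_a\ge\beta_a$. Split $\Omega\setminus(\Omega_0-k)$ according to the first index $a$ with $\varphi_a(n)<\beta'_a$ and to the value $\varphi_a(n)$. This gives finitely many pieces. Each consists of the lattice points of a polyhedron with recession cone $C\cap\ker\varphi_a$, which is a proper face. By \eqref{eq:bdry}, $g=LG$ is algebraic [rational]. [In the strict case $L\in\Z[x]$, so $G$ is rational.]

In general, Lemma~\ref{lem:int} gives $y\in\Q(x,g)$ with $L(G-y)=0$. Substitute $x=t\cdot(\eta_1,\dots,\eta_{d-1},1)$. Then $\delta=t\,\partial/\partial t$, and $G$, $g$, $y$ lie in $\Q(\eta)(\!(t)\!)$. In the field of Puiseux series in $t$ over $\overline{\Q(\eta)}$, the operator $L$ has a full basis of solutions that are algebraic over $\Q(x)$. The series $G-y$ is a linear combination of them with coefficients in $\overline{\Q(\eta)}$. Hence $G$ is algebraic.

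\emph{Step 2: removing $Q$.} We remove the factors of $Q$ one at a time. Write a factor as
\[
\ell_i(s)+c_i+j=\kappa\,(\ell(s)+\alpha),\qquad \ell\text{ primitive},\ \kappa\in\Z_{>0},\ \alpha\in\Q,
\]
and now put $\delta=\ell(\theta)$. It suffices to prove the following: if $G=Q'(\theta)F$ with $Q'\in\Q[s]$, and $(\delta+\alpha)G$ is algebraic [rational], then so is $G$.

The series $G$ is almost integral, and $\delta+\alpha$ is isotrivial because $\alpha\in\Q$. Lemma~\ref{lem:int}, applied to an integer multiple of $\delta+\alpha$, gives $y\in\Q(x,(\delta+\alpha)G)$ with
\[
(\delta+\alpha)(G-y)=0 .
\]
This $y$ is algebraic [rational]. If $\alpha\notin\Z$, then $\delta+\alpha$ is injective on $\Q(\!(x_1)\!)\cdots(\!(x_d)\!)$, and $G=y$.

If $\alpha\in\Z$, then $c_i\in\Z$, so $\ell\ge0$ on $C$ by \eqref{eq:pos}. Thus $\ell$ is bounded below on $\Pi$, and $C\cap\ker\ell$ is a proper face. Choose monomial coordinates $(\eta,t)$ with $\delta=t\,\partial/\partial t$, and write $G=\sum_{k\ge k_0}G_k(\eta)t^k$. The term $G_kt^k$ equals $Q'(\theta)F_{\Pi\cap\{\ell=k\}}$. By \eqref{eq:bdry}, the field $\K_0$ generated over $\Q(\eta)$ by all $G_k$ is algebraic over $\Q(\eta)$ [equal to $\Q(\eta)$]. Both $G$ and $y$ lie in $\K_0(\!(t)\!)$, where the kernel of $\delta+\alpha$ is $\K_0\,t^{-\alpha}$. Hence $G\in y+\K_0\,t^{-\alpha}$ is algebraic [rational].
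\end{proof}

\section{Examples}\label{sec:examples}

We begin with the series from the introduction.

\begin{ex}\label{ex:appell}
For a non-zero complex polynomial $P$, consider
\[
F=\sum_{m,n\ge0}P(m,n)\,\frac{(1)_{m+n}(\frac12)_m(\frac12)_n}{(2)_{m+n}\,m!\,n!}\,x^my^n .
\]
It is balanced. The two rays have height $1$ and the quadrant has height $2$, so only (c) is in question. We have
\[
\xi_\lambda(z)=\chi(z_1)+\chi(z_2)-\begin{cases}1&\text{if }z_1+z_2=-1,\\0&\text{otherwise,}\end{cases}
\qquad\chi(a)=\fr{a+\tfrac12}_\lambda-\fr{a+1}_\lambda+\tfrac12\in\{0,1\}.
\]
Here $\chi(a)=0$ exactly when $a\in\N$, or $a\in-\frac12-\N$, or $\{\lambda a\}>\frac12$. On the line $z_1+z_2=-1$, this happens for both coordinates only at $z=(-\frac12,-\frac12)$. Hence
\[
F\text{ is algebraic}\iff P(-\tfrac12,-\tfrac12)=0,
\]
and $F$ is never rational. The two series in \eqref{eq:appell} correspond to $P=2m+1$ and $P=1$. The pair $(3)_{m+3n}/(2)_{m+3n}$ corresponds to $P=(m+3n+2)/2$. The obstruction sits in codimension two, which is why it has no counterpart in Theorem~\ref{thm:FY}.
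\end{ex}

The next example shows that (d) is needed both for $C$ and for its proper faces.

\begin{ex}
The super Catalan numbers $S(m,n)=\frac{(2m)!\,(2n)!}{m!\,n!\,(m+n)!}$ are integers~\cite{Gessel}. For all $a,b\ge1$, Corollary~\ref{cor:fact} gives the following table.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|ccc|l}
u(m,n)&h(\{1\})&h(\{2\})&h(\{1,2\})&\sum u(m,n)x^my^n\\\hline
\binom{am+bn}{am}&0&0&1&\text{rational}\\
\binom{am+bn}{am}^2&0&0&2&\text{algebraic, not rational}\\
\binom{am+bn}{am}^3&0&0&3&\text{transcendental}\\
S(m,n)\binom{am+bn}{am}&1&1&2&\text{algebraic, not rational}\\
S(m,n)^2&2&2&2&\text{transcendental}
\end{array}
\]
\end{ex}

The criterion handles families with arbitrarily many variables just as easily.

\begin{ex}
Take a graph on the vertices $1,\dots,d$, with multiple edges allowed but no loops, and put
\[
F=\sum_{n\in\N^d}\ \prod_{\text{edges }\{i,j\}}\binom{n_i+n_j}{n_i}\,x^n .
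\]
An edge contributes $1$ to $h(J)$ if both of its ends lie in $J$, and $0$ otherwise. So $h(J)$ is the number of edges inside $J$. By Corollary~\ref{cor:fact}, $F$ is rational if and only if the graph is a forest. It is algebraic if and only if every connected component contains at most one cycle. For the triangle this agrees with Carlitz's classical formula $F=((1-x_1-x_2-x_3)^2-4x_1x_2x_3)^{-1/2}$.
\end{ex}

In the last example, the nature of the series depends only on the region of summation.

\begin{ex}
Let $C\subseteq\R_{\ge0}^3$ be a rational cone of dimension three, and let
\[
F=\sum_{n\in C\cap\Z^3}\frac{(n_1+n_2+n_3)!}{n_1!\,n_2!\,n_3!}\,x^n .
\]
The height of a non-zero face is one less than the number of coordinates that do not vanish identically on it. So (d) can fail only on a ray. Hence $F$ is algebraic if and only if every extremal ray of $C$ lies in a coordinate plane. It is rational if and only if every extremal ray is a coordinate axis, that is, if and only if $C$ is the whole octant.
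\end{ex}

\end{document}
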